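\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\co}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sL}{\mathscr L}
\newcommand{\LL}{\mathbb L}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\iso}{\xrightarrow{\sim}}

\theoremstyle{plain}
\newtheorem{BigThm}{Theorem}
\renewcommand{\theBigThm}{\Alph{BigThm}}
\swapnumbers
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsubsection}
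\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{document}

\title{Newton strata and the canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over the complex numbers, a variation of Hodge structure forces positivity on the canonical class of its base. The first part of this paper proves a counterpart for arbitrary $F$-isocrystals, in every dimension and every positive characteristic: on a normal projective variety that is not uniruled, the canonical class dominates a positive multiple of the divisor where the Newton polygon jumps. We deduce that a projective variety over a finite field with a large semisimple $\ell$-adic local system is of general type. In the second part we prove an explicit inequality for subvarieties of spinor Shimura varieties modulo $p$, which identifies Lang's exceptional locus with the supersingular locus.
\end{abstract}

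\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the birational geometry of varieties in characteristic $p$ that carry a family of cohomology groups. Reductions of Shimura varieties and their subvarieties are the motivating examples.

A complex variety with a generically immersive period map is of log general type \cite{Zuo2,BC}. A complex projective manifold with a large representation of its fundamental group, Zariski dense in a semisimple group, is of general type \cite{Zuo1}. The naive translation of the first statement to characteristic $p$ is false. For instance, the supersingular loci of spinor Shimura varieties, determined by Howard and Pappas \cite{HP}, are covered by rational curves. The $F$-crystal varies along these curves, but its isogeny class does not.

We will show that positivity is restored when variation is measured by the Newton stratification. We state the general results first, and then return to Shimura varieties.

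\subsection{Newton strata of $F$-isocrystals}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $Y$ be a normal projective variety of dimension $n\ge1$ over $k$.

\subsubsection{}
Let $\cE$ be a convergent $F$-isocrystal on the smooth locus of $Y$, for example the crystalline cohomology of a smooth proper family. Its \emph{jump divisor} $\Delta=\Delta(\cE)$ is the sum of the prime divisors of $Y$ at whose generic points the Newton polygon is not the generic one.

\begin{BigThm}\label{A}
If $Y$ is not uniruled, there is a rational number $\epsilon>0$ such that
\[
K_Y-\epsilon\Delta
\]
is pseudo-effective.
\end{BigThm}

There is no hypothesis on $p$, on the singularities of $Y$, or on the slopes of $\cE$. Nothing is assumed to lift to characteristic $0$, and the Kodaira--Spencer map may vanish identically.

We say that a variety is of \emph{general type} if every normal projective variety birational to it has big canonical divisor. This definition does not require resolution of singularities.

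\begin{BigThm}\label{B}
Let $\cE$ be a convergent $F$-isocrystal on all of $Y$.
\begin{enumerate}
\item If $\Delta$ is big, then $Y$ is of general type and is not uniruled.
\item Suppose that some generically finite morphism from $Y$ to a projective variety contracts every curve on which the Newton polygon is constant. Then $\Delta$ is big.
\end{enumerate}
\end{BigThm}

\subsubsection{}
The theory of companions turns this into a statement about fundamental groups. Let $k=\bar\F_p$, and fix a prime $\ell\ne p$. A lisse $\bar\Q_\ell$-sheaf on $Y$ is \emph{large} if it has infinite monodromy on the normalization of every curve in $Y$.

\begin{BigThm}\label{C}
Let $Y_0$ be a model of $Y$ over a finite field, and let $\LL$ be a semisimple lisse $\bar\Q_\ell$-sheaf on $Y_0$ whose pullback to $Y$ is large. Then $Y$ and all its closed subvarieties are of general type.
\end{BigThm}

\begin{remark}
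Semisimplicity cannot be dropped, as the unipotent local systems on an abelian variety show. To conclude that $Y$ itself is of general type, it is enough that some generically finite morphism to a projective variety contract the curves with finite monodromy.
\end{remark}

\subsection{Spinor Shimura varieties}

For the Shimura varieties of \cite{HP} we can allow a boundary and make the constants explicit.

\subsubsection{}
Let $p>2$ and $k=\bar\F_p$. Let $V$ be a self-dual quadratic space over $\Z_{(p)}$ of signature $(m,2)$. Write $S$ for the fiber over $k$ of the canonical integral model of the Shimura variety for $\GSpin(V)$, with hyperspecial level at $p$ and sufficiently small level away from $p$. Let $\lambda$ be the class of the tautological line bundle. A point outside the supersingular locus $S_{ss}$ has a \emph{height} $h\ge 1$: the smallest slope of the crystalline realization of $V$ at that point is $-1/h$.

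Let $X\subset S$ be a closed subvariety, and let $Y$ be a normal projective variety birational to $X$. Let $D$ be the sum of the prime divisors of $Y$ at whose generic points the rational map $Y\dashrightarrow S$ is undefined. We say that $X$ is of \emph{log general type} if $K_Y+D$ is big for every such $Y$.

\begin{BigThm}\label{D}
If $X$ has dimension $d\ge1$ and its generic point has height $h$, then
\[
K_Y+D-\Big(d-1-\frac1p-\cdots-\frac1{p^{h-1}}\Big)\lambda
\]
is $\Q$-linearly equivalent to an effective divisor.
\end{BigThm}

\begin{BigThm}\label{E}
Every closed subvariety of $S$ not contained in $S_{ss}$ is of log general type. If $m\ge3$, then $S_{ss}$ is the Zariski closure of the union of the subvarieties of positive dimension that are not of log general type.
\end{BigThm}

Thus the supersingular locus can be recovered from the variety $S$ alone.

\subsection{Earlier work and open questions}

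\subsubsection{}
Tsuzuki \cite{Tsu} proved that Newton polygons are constant on abelian varieties. Baudin, Patakfalvi and Zhang \cite[Theorem C]{BPZ} recently extended this to smooth projective varieties with $\mu_{\max}(\Omega^1)\le0$ for an ample polarization, and deduced isotriviality theorems for families with trivial canonical bundle. Theirs is the closest earlier result. Proposition \ref{prop:arakelov} below is a quantitative form of it, valid for all movable classes. Theorem \ref{A} replaces $\mu_{\max}(\Omega^1)$ by the canonical class, as the work of Campana and P\u aun \cite{CP} does over $\mathbb C$.

For Siegel varieties of genus $g$ with $p\ge g^2+3g+1$, Alexandre \cite{Ale} showed that smooth subvarieties of codimension less than $g$, meeting the boundary normally, are of log general type.

\subsubsection{}
Our use of foliations follows Miyaoka, Ekedahl \cite{Eke}, Shepherd-Barron and Langer \cite{Lan2}. Langer's generic semipositivity theorem needs a lower bound on $p$. It is pointed out in \cite[Remark 1.7]{BPZ}, with a reference for the argument, that this bound can be removed when $K_Y\equiv0$ if one assumes resolution of singularities. That remark prompted Proposition \ref{prop:miyaoka}. We avoid resolution by a form of N\'eron smoothening.

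The modification of lattices in \S\ref{s:lattices} is a variant of Langton's method \cite{Lgt}, which Esnault and Shiho \cite{ES} applied to isocrystals. Controlling such a process by a decreasing height is an idea used by R\"ossler and by Yuan for abelian varieties; see \cite{Yua}.

\subsubsection{}
Two natural extensions are not proved here. One is a version of Theorems \ref{A}--\ref{C} with a boundary divisor. The other is Theorem \ref{C} for $Y$ under the sole assumption that the monodromy is infinite on the curves through a very general point.

\subsection{Plan of the paper}
Section \ref{s:slopes} sets up slopes of vector bundles over the perfection of $Y$. In \S\ref{s:foliations} we bound the largest slope of $\Omega^1_Y$ by the degree of $K_Y$. In \S\ref{s:lattices} we bound the degree of $\Delta$ by that slope, which gives Theorem \ref{A}. On the way we show that the Griffiths line bundle of an $F$-crystal is nef. This is used in \S\ref{s:general type} to prove Theorems \ref{B} and \ref{C}. Shimura varieties are treated in \S\ref{s:spin}.

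\subsection{Conventions}
Varieties are integral, and $F$ denotes the absolute Frobenius. Uniruledness is not required to be separable.

Divisors on a normal projective variety are Weil divisors. We write $A\succeq B$ if $A-B$ is $\Q$-linearly equivalent to an effective divisor. For an ample divisor $A_0$, we call $B$ \emph{big} if $B\succeq\epsilon A_0$ for some $\epsilon>0$, and \emph{pseudo-effective} if $B\succeq-\epsilon A_0$ for all $\epsilon>0$. Both properties are preserved by pushforward along generically finite surjections. An effective divisor is big if and only if its complement carries $\dim Y$ algebraically independent regular functions.

\section{Slopes over the perfection}\label{s:slopes}

Let $Y$ be a normal projective variety of dimension $n$ with function field $K$.

\subsection{Degrees}

\subsubsection{}\label{sss:degree}
A \emph{degree} on $Y$ is a homomorphism $\deg:\mathrm{Cl}(Y)\to\R$ that is non-negative on effective divisors. A $\Q$-divisor $B$ is pseudo-effective if and only if $\deg B\ge0$ for every degree.

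To see the nontrivial implication, note that $q(A)=\inf\{t: tA_0\succeq A\}$ is a finite sublinear function on $\mathrm{Cl}(Y)_\Q$. If $B$ is not pseudo-effective then $q(-B)>0$. The Hahn--Banach theorem gives a linear form bounded by $q$ and equal to $q$ at $-B$. This form is a degree, and it is negative on $B$.

\subsubsection{}
Fix a degree. A \emph{bundle} will mean a vector bundle on a smooth open subset $U\subset Y$ whose complement has codimension at least two. We shrink $U$ freely. A \emph{perfect bundle} is a vector bundle on $U^\perf$. It descends to a finite level, so it has a degree and a slope.

Subbundles of a perfect bundle $E$ correspond to subspaces of its fiber over $K^\perf$. Their slopes are bounded above, since $E$ embeds in a sum of copies of a line bundle.

The supremum $\mu^+(E)$ of these slopes is attained. Indeed, let $r$ be the largest rank in which it can be approached. Suppose there are two distinct subbundles of rank $r$ and slope at least $\mu^+(E)-\epsilon$. The saturation of their sum has larger rank and slope at least $\mu^+(E)-2r\epsilon$, which is impossible for small $\epsilon$. So for small $\epsilon$ there is only one such subbundle, and it attains the supremum. (Compare \cite{GKP} and \cite{Lan1}.)

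Hence $E$ has a Harder--Narasimhan filtration. We call its slopes the \emph{slopes of $E$}, and write $\mu^-(E)$ for the smallest. There is no nonzero map $E\to E'$ when $\mu^-(E)>\mu^+(E')$, and $F^*$ multiplies all slopes by $p$. For a bundle, these notions always refer to its pullback to the perfection.

\begin{lemma}\label{lem:tensor}
We have
\[
\mu^-(E\otimes E')\ge\mu^-(E)+\mu^-(E'),\qquad \mu^+(E\otimes E')\le\mu^+(E)+\mu^+(E').
\]
\end{lemma}

\begin{proof}
We repeat the argument of Ramanan and Ramanathan. It suffices to show that $\sum\mu^+(E_i)\ge0$ whenever $E_1\otimes E_2\otimes E_3$ has a nonzero section $s$. For the first inequality one applies this to $E^\vee$, $E'^\vee$ and the last Harder--Narasimhan quotient of $E\otimes E'$. The second inequality is dual to the first.

The generic value of $s$ is unstable for $\prod\GL(E_i)$. Kempf's optimal cocharacter \cite{Kem} is defined over the perfect field $K^\perf$, and gives decreasing filtrations $E_i^j$ by subbundles. Let $\bar s$ be the leading term of $s$ for the product filtration. By \cite[Proposition 1.12]{RR} there is a homogeneous polynomial $f$ of degree $e>0$, with $f(\bar s)\ne0$, which transforms under $\prod_{i,j}\GL(\mathrm{gr}^jE_i)$ by the character $\prod\det^{cj}$ for some $c>0$. The space of such polynomials is defined over $k$, so we may take $f$ with coefficients in $k$.

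Then $f(\bar s)$ is a nonzero regular section of $\bigotimes\det(\mathrm{gr}^jE_i)^{cj}$. Since $f$ is a polynomial, only weights $j\ge0$ occur. Scaling $E_i$ shows that $c\sum_{j\ge1}\mathrm{rank}\,E_i^j=e$ for each $i$. Therefore
\[
0\le c\sum_i\sum_{j\ge1}\deg E_i^j\le e\sum_i\mu^+(E_i).\qedhere
\]
\end{proof}

\subsection{Descent of the filtration}

A \emph{foliation} is a subbundle of $T_Y$, defined over $K$, that is closed under brackets and $p$-th powers. If $P$ is a nontrivial step of the Harder--Narasimhan filtration of $E$, its \emph{gap} is $\mu^-(P)-\mu^+(E/P)>0$.

\begin{lemma}\label{lem:descent}
Let $E$ be a bundle, and let $P$ be a step of its Harder--Narasimhan filtration with gap $\delta$.
\begin{enumerate}
\item If $P$ is not defined over $K$, there is a nonzero map of bundles $T_Y\to G$ whose kernel is a foliation, with $\mu^+(G)\le-p\delta$.
\item If $\delta>\mu^+(\Omega^1_Y)$, then $P$ is defined over $K$ and is stable under every connection on $E$.
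\end{enumerate}
\end{lemma}

\begin{proof}
In (i), let $b\ge1$ be minimal such that $P$ is defined over $K^{1/p^b}$. Then $P$ corresponds to a subbundle $P_b\subset F^{b*}E$. By Cartier descent, $P_b$ is not stable under the canonical connection. Its second fundamental form is therefore a nonzero map
\[
T_Y\to G=\mathcal{H}om(P_b,F^{b*}E/P_b).
\]
Lemma \ref{lem:tensor} gives $\mu^+(G)\le-p^b\delta$. The kernel consists of the derivations that preserve $P_b$. It is a foliation because the connection has vanishing curvature and $p$-curvature.

Such a map forces $\mu^+(\Omega_Y^1)\ge p\delta$, which gives the first claim of (ii). The second claim holds because the linear map $P\to(E/P)\otimes\Omega^1_Y$ vanishes by Lemma \ref{lem:tensor}.
\end{proof}

\section{Varieties that are not uniruled}\label{s:foliations}

\subsection{Bend and break on a normal variety}

We need the following for quotients by foliations, which can be very singular.

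\begin{proposition}\label{prop:bdpp}
Let $Z$ be a normal projective variety. If $K_Z$ is not pseudo-effective, then $Z$ is uniruled.
\end{proposition}

\begin{proof}
We may assume that $k$ is uncountable. Put $n=\dim Z$, and fix a nonzero rational $n$-form $\theta$.

\emph{Step 1: charts.}
Cover $Z$ by finitely many affine open sets $Z_i$. Each $Z_i\cap Z^\sm$ is a finite union of sets $\{g\ne0\}$ of the following kind. There is a closed embedding $Z_i\subset\mathbb A^n\times\mathbb A^s$ with coordinates $(x,y)$. There are polynomials $f=(f_1,\ldots,f_s)$ that vanish on $Z_i$ and define it where $g\ne0$. Finally, $g$ is divisible by $J=\det(\partial f/\partial y)$. Let $\mathfrak a_i\subset\co_{Z_i}$ be the ideal generated by these finitely many $g$.

Choose a normal projective $\pi:Z'\to Z$, an isomorphism over $Z^\sm$, with three properties: every $\mathfrak a_i$ becomes invertible; the divisor of $\theta$ on $Z^\sm$ extends to a Cartier divisor $B_0$; and $Z'\smallsetminus Z^\sm$ is the support of an effective Cartier divisor $E$.

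For each chart write $\theta=\phi\,dx_1\wedge\cdots\wedge dx_n$. On the open subset of $\pi^{-1}(Z_i)$ where $g$ generates $\mathfrak a_i$, the divisor $\mathrm{div}(\phi g^{3n})-B_0$ is supported on $E$. These open subsets cover $Z'$. Hence, for large $c$, the Cartier divisor $B=B_0+cE$ satisfies
\begin{equation}\label{eq:chart}
\mathrm{div}(\phi g^{3n})\le B
\end{equation}
on each of them.

As $\pi_*B=K_Z$, the divisor $B$ is not pseudo-effective. By the duality between divisors and movable curves \cite[Theorem 2.22]{FL}, it has negative degree on a covering family of irreducible curves. Let $C\to Z'$ be the normalization of a general member.

\emph{Step 2: a smooth model along $C$.}
Let $\Sigma\subset C$ be the preimage of $E$. Fix a point of $\Sigma$, with local ring $\co$ and uniformizer $t$, and choose a chart whose open subset contains its image. We get an $\co$-point $(x_0,y_0)$ of $Z_i$. Let $e\ge1$ and $j\le e$ be the orders of $g$ and $J$ at this point. Substitute
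\[
x=x_0+t^{2e+1}u,\qquad y=y_0+t^{e+1}v .
\]
Multiply the vector $f$ by the adjugate of $(\partial f/\partial y)(x_0,y_0)$, and divide by $t^{e+1+j}$. The resulting equations have coefficients in $\co$, and modulo $t$ they read
\[
(\text{unit})\cdot v+(\text{linear in }u)=0.
\]
They therefore define an $\co$-scheme that is \'etale over the $u$-space along its special fiber. The function $g/t^e$ is a unit along that fiber.

After shrinking, we obtain a smooth affine $\co$-scheme mapping to $Z$. Its generic fiber is open in $Z^\sm_{k(C)}$, and it contains the section $u=v=0$. The form $dx_1\wedge\cdots\wedge dx_n$ vanishes to order $n(2e+1)\le3ne$ along its special fiber.

Spread out these schemes and glue them to $Z^\sm\times(C\smallsetminus\Sigma)$. We get a smooth separated morphism $\cZ\to C$, with a section and a map $\cZ\to Z$. Let $N$ be the normal bundle of the section. Computing its degree by means of $\theta$, and using (\ref{eq:chart}), we find
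\[
\deg N\ge-B\cdot C>0 .
\]

\emph{Step 3: bending.}
Fix $c_0\in C\smallsetminus\Sigma$, and pull back $\cZ$ by a Frobenius morphism of $C$ of degree $p^b$. The sections of the pullback form an algebraic space locally of finite type \cite{Art}. Near the given section, those that agree with it at $c_0$ form a space of dimension at least $p^b\deg N-n\,g(C)$. This is positive for large $b$.

Distinct sections give distinct morphisms to $Z$. So we have a nonconstant morphism from a smooth projective curve to $Z$ that deforms with one point fixed. Mori's lemma \cite[Proposition 3.1]{Deb} gives a rational curve through the image of $c_0$. Thus a rational curve passes through a general point of $Z$.
\end{proof}

\subsection{Generic semipositivity}

\begin{proposition}\label{prop:miyaoka}
If $Y$ is not uniruled, then every degree satisfies
\[
\deg K_Y\ge0\qquad\text{and}\qquad\mu^+(\Omega^1_Y)\le n^2\deg K_Y .
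\]
\end{proposition}

\begin{proof}
Put $\kappa=\deg K_Y$. For a foliation $\cF$, the quotient $Y/\cF$ is normal and projective. It is not uniruled, since it dominates $Y^{(p)}$. Its canonical class pulls back to $K_Y-(p-1)c_1(\cF)$, by \cite[Corollary 3.4]{Eke}. Proposition \ref{prop:bdpp} now gives $\kappa\ge0$ and
\begin{equation}\label{eq:fol}
\deg\cF\le\kappa,\qquad\deg(T_Y/\cF)\ge-2\kappa .
\end{equation}
In the situation of Lemma \ref{lem:descent}(i), the second inequality gives $p\delta\le2\kappa$. Hence every Harder--Narasimhan step with gap greater than $\kappa$ is defined over $K$.

Let $t_1\ge\cdots\ge t_n$ be the slopes of $T_Y$, counted with multiplicity. Their sum is $-\kappa$. Suppose that $t_1>n\kappa$. Since $t_n\le0$, some step has gap greater than $\kappa$. Let $\cF$ be the first such step. It is defined over $K$, and $t=\mu^-(\cF)$ satisfies $t>\kappa\ge0$ and $t>\mu^+(T_Y/\cF)$.

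The bracket gives a linear map $\cF\otimes\cF\to T_Y/\cF$, which vanishes by Lemma \ref{lem:tensor}. The $p$-th power then gives a linear map $F^*\cF\to T_Y/\cF$, which also vanishes. So $\cF$ is a foliation of degree greater than $\kappa$, contradicting (\ref{eq:fol}).

Thus $t_1\le n\kappa$, and $\mu^+(\Omega^1_Y)=-t_n\le\kappa+(n-1)n\kappa\le n^2\kappa$.
\end{proof}

\section{Lattices in $F$-isocrystals}\label{s:lattices}

Let $Y$ be as in \S\ref{s:slopes}, and let $(\cE,\Phi)$ be a convergent $F$-isocrystal of rank $r$ on $Y^\sm$. Recall that on a smooth variety the Newton polygon rises under specialization, and that the locus where it is not generic has pure codimension one; see \cite{Kat,dJO} and \cite[Theorem 3.12]{Ked1}.

\subsection{The Griffiths line bundle}

\subsubsection{}\label{sss:extend}
Evaluating $\cE$ on Witt vectors gives a finite projective $W(R)[1/p]$-module for every affine open $\mathrm{Spec}\,R$ of the perfection of $Y^\sm$. A \emph{lattice} is a $W(K^\perf)$-lattice $M$ in the generic value of $\cE$.

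We use two results of Bhatt and Scholze \cite{BS}. First, the functor of lattices in $W(R)[1/p]^N$ is a union of perfections of projective varieties. Second, an inclusion of lattices $M'\subset M$ over a perfect scheme has a determinant line bundle $\det(M/M')$. It commutes with base change, is multiplicative in chains, and is the usual determinant when $M/M'$ is a vector bundle.

Locally $\cE$ is a direct summand of a free module. Add to $M$ a lattice in the complementary summand, and apply the first result. It follows that $M$ extends uniquely to a locally free $W(\co)$-lattice away from codimension two. If $Y$ is smooth, $M$ extends over the whole perfection of some normal projective $Y'$ mapping birationally to $Y$. Inclusions between lattices extend as well. We write $\bar M$ for the perfect bundle $M/pM$.

\subsubsection{}
Abbreviate $\Phi(F^*M)$ to $\Phi M$. We say that $M$ has \emph{width} $w$ if $p^wM\subset\Phi M\subset M$. Its \emph{Griffiths line bundle} is then
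\[
\lambda(M)=\det(M/\Phi M).
\]
Computing $\det(M/p\Phi M)$ in two ways gives $\det\bar M\cong F^*\det\bar M$. Hence $\deg\bar M=0$ for every degree.

We call $M$ a \emph{crystal} if it comes from a locally free crystal on a smooth open subset with complement of codimension at least two. In that case $\bar M$ is a bundle with a connection. After multiplying $\Phi$ by a power of $p$, we may assume that $\cE$ comes from a coherent $F$-crystal \cite[Theorem 2.4.2]{Ber}. Its reflexive hull is a crystal of some width.

\begin{lemma}\label{lem:modify}
Fix a degree. Let $M$ have width $w$, and let $b\ge0$ be such that $\bar M$ has no slope in $(b/p,b]$. Let $N\subset\bar M$ be the part with slopes greater than $b$, and let $M'\subset M$ be its preimage. Then $M'$ has width $w$, and
\[
\deg\lambda(M')=\deg\lambda(M)-(p-1)\deg N .
\]
\end{lemma}

\begin{proof}
The maps $F^*N\to\bar M/N$ and $N\to F^*(\bar M/N)$ induced by $\Phi$ and $p^w\Phi^{-1}$ vanish for reasons of slope. So $M'$ has width $w$. Computing $\det(M/\Phi M')$ in two ways gives
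\[
\deg\lambda(M')+\deg(\bar M/N)=\deg\lambda(M)+p\deg(\bar M/N).
\]
Now use $\deg(\bar M/N)=-\deg N$.
\end{proof}

\begin{proposition}\label{prop:nef}
For every lattice $M$ of width $w$ and every degree,
\[
\deg\lambda(M)\ge\mu^+(\bar M)\ge0 .
\]
\end{proposition}

\begin{proof}
Let $\delta(M)$ be the degree of the part of $\bar M$ with positive slopes. It is the largest degree of a subbundle, so $\delta(M)\ge\mu^+(\bar M)\ge0$.

Consider the lattices $\Phi M+p^iM$ for $0\le i\le w$. Each successive quotient receives a generically surjective map from $\bar M$, and so has degree at least $-\delta(M)$. Thus
\begin{equation}\label{eq:lower}
\deg\lambda(M)\ge-w\,\delta(M).
\end{equation}

Apply Lemma \ref{lem:modify} repeatedly with $b=0$ to get lattices $M=M_0,M_1,\ldots$ of width $w$, with positive parts $N_j\subset\bar M_j$. The exact sequence
\[
0\to\bar M_j/N_j\to\bar M_{j+1}\to N_j\to0
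\]
shows that $\delta(M_{j+1})\le\delta(M_j)$. By (\ref{eq:lower}), the sequence $\deg\lambda(M_j)$ is bounded below. It drops by $(p-1)\delta(M_j)$ at each step, so $\delta(M_j)\to0$. By (\ref{eq:lower}) again, its limit is non-negative. Hence $\deg\lambda(M)\ge(p-1)\delta(M)$.
\end{proof}

\subsection{Hasse invariants}

\begin{proposition}\label{prop:hasse}
Let $M$ be a lattice with $\Phi M\subset M$. There is a constant $c(M)>0$ such that every degree satisfies
\[
\deg\Delta\le c(M)\,\mu^+(\bar M).
\]
One constant $c=c(\cE)$ works for all such $M$ that are crystals.
\end{proposition}

\begin{proof}
Let $\nu_i(y)$ be the smallest Newton slope of $\wedge^i\cE$ at $y$, and let $\eta$ be the generic point. Let $\Delta_i$ be the sum of the prime divisors whose generic points $\xi$ satisfy $\nu_i(\xi)>\nu_i(\eta)$. Then $\Delta\le\sum_{i=1}^r\Delta_i$. Choose an integer $e>2^r$ such that
\[
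(e-2^r)\,\nu_i(\xi)>e\,\nu_i(\eta)
\]
for these finitely many pairs $(i,\xi)$. It does not depend on $M$.

Let $p^{v_i}$ be the exact power of $p$ dividing $\Phi^e$ on $\wedge^iM$ at $\eta$. Then $v_i\le e\,\nu_i(\eta)$. The same power divides $\Phi^e$ everywhere, and the quotient reduces to a nonzero map
\[
\phi_i:F^{e*}\wedge^i\bar M\to\wedge^i\bar M .
\]

Katz's slope estimate \cite[1.4.3]{Kat} says that on an $F$-crystal of rank $\rho$ over a perfect field, with all slopes at least $\nu$, the iterate $\Phi^{a+\rho-1}$ is divisible by $p^{\lceil a\nu\rceil}$. By the choice of $e$, the map $\phi_i$ therefore vanishes along $\Delta_i$. Let $\tau>0$ be a lower bound for the orders of vanishing. If $M$ is a crystal, then $\phi_i$ can be computed on a local $p$-adic lift with a lift of Frobenius. It is then defined before perfection, and we may take $\tau=1$.

Since $\phi_i\ne0$, we get
\[
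\tau\deg\Delta_i\le\mu^+(\wedge^i\bar M)-p^e\mu^-(\wedge^i\bar M).
\]
The exterior power is both a subbundle and a quotient of the tensor power, and $\mu^-(\bar M)\ge-(r-1)\mu^+(\bar M)$. By Lemma \ref{lem:tensor}, the right side is at most $r^2p^e\mu^+(\bar M)$. So we may take $c(M)=r^3p^e/\tau$.
\end{proof}

\subsection{The main inequality}

So far lattices could be modified freely over the perfection. To keep a uniform constant in Proposition \ref{prop:hasse} we must stay among crystals, and this is where the cotangent bundle enters.

\begin{proposition}\label{prop:arakelov}
Every degree satisfies
\[
\deg\Delta\le c(\cE)\,p^r\max\{\mu^+(\Omega^1_Y),0\}.
\]
\end{proposition}

\begin{proof}
Fix $\alpha>\max\{\mu^+(\Omega^1_Y),0\}$. Let $M$ be a crystal of width $w$, and suppose that $\mu^+(\bar M)>p^r\alpha$.

One of the $r$ intervals $(p^i\alpha,p^{i+1}\alpha]$, $0\le i<r$, contains no slope of $\bar M$. Apply Lemma \ref{lem:modify} with $b=p^{i+1}\alpha$. The step $N$ has gap greater than $\alpha$. By Lemma \ref{lem:descent}(ii) it is defined over $K$ and is horizontal. Its preimage $M'$ is therefore stable under the connection on every local lift, and so is again a crystal of width $w$. Moreover
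\[
\deg\lambda(M')\le\deg\lambda(M)-\alpha .
\]

By Proposition \ref{prop:nef}, this can be repeated only finitely often. We arrive at a crystal with $\mu^+(\bar M)\le p^r\alpha$. Now apply Proposition \ref{prop:hasse} and take the infimum over $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Propositions \ref{prop:miyaoka} and \ref{prop:arakelov} give
\[
\deg\Delta\le c(\cE)\,p^rn^2\deg K_Y
\]
for every degree. The constant does not depend on the degree, so the theorem follows from \S\ref{sss:degree}.
\end{proof}

\begin{remark}\label{rem:curves}
Proposition \ref{prop:arakelov} contains the known fact that Newton polygons are constant on smooth projective curves of genus $0$ or $1$.
\end{remark}

\section{Varieties of general type}\label{s:general type}

\subsection{Bigness of the jump divisor}

\begin{lemma}\label{lem:minimal}
There is a lattice $M$ of some width such that $\lambda(M)$ is $\Q$-linearly equivalent to a divisor supported on $\Delta$.
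\end{lemma}

\begin{proof}
Over $K^\perf$ the isocrystal is the sum of its isoclinic parts $\cE_s$, with slopes $s\ge0$. Choose $e\ge1$ with $es\in\Z$ for all $s$. Each $\cE_s$ contains a lattice $M_s$ with $\Phi^eM_s=p^{es}M_s$. After adding its images under $\Phi,\ldots,\Phi^{e-1}$, we may assume that it is $\Phi$-stable. Put $M=\bigoplus M_s$.

The line bundle $\det(M/\Phi^eM)$ is the $(1+p+\cdots+p^{e-1})$-th power of $\lambda(M)$. Its generic fiber is $\bigotimes\det(M_s/pM_s)^{es}$. The isomorphism $p^{-es}\Phi^e$ trivializes the $(p^e-1)$-th power of $\det(M_s/pM_s)$. This gives a rational section of a positive power of $\lambda(M)$.

Let $\xi$ be the generic point of a prime divisor not in $\Delta$. Embed its completed local ring in $R=\overline{k(\xi)}[\![t]\!]$. The Newton polygon is constant on $\mathrm{Spec}\,R$, so the isocrystal becomes constant over $R^\perf$, by \cite[Theorem 2.7.4]{Kat}. Over an algebraic closure of the fraction field, $M_s$ is spanned by solutions of $\Phi^ex=p^{es}x$, and all such solutions are constant. Hence $M$ becomes a constant lattice over $R^\perf$. Our section thus has neither a zero nor a pole at $\xi$.
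\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(i) Choose $n$ algebraically independent regular functions on $Y\smallsetminus\Delta$. By Remark \ref{rem:curves}, a rational curve through a general point misses $\Delta$. These functions would be constant on it, so $Y$ is not uniruled.

Let $Y'\to Y$ be birational, with $Y'$ normal and projective. The poles of the same functions lie in the jump divisor of $Y'$, which is therefore big. By Theorem \ref{A}, $K_{Y'}$ is big. Every normal projective model is dominated by such a $Y'$.

(ii) Let $f:Y\to Z$ be the given morphism. Under an alteration, the jump divisor pushes forward to a divisor supported on $\Delta$. So by \cite{dJ} we may assume that $Y$ is smooth.

Take $M$ as in Lemma \ref{lem:minimal}, and extend it over the perfection of a model $Y'$ as in \S\ref{sss:extend}. Then $\lambda=\lambda(M)$ is a $\Q$-line bundle on $Y'$. It is nef, by Proposition \ref{prop:nef} applied to the normalizations of the curves in $Y'$.

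We claim that $(\lambda^d\cdot T)>0$ for every morphism $T\to Y'$ from a projective variety of dimension $d$ whose image in $Z$ has dimension $d$. We use induction on $d$, the case $d=0$ being trivial. After an alteration, $T$ is smooth. The locus in $T$ where the Newton polygon is not generic is then a divisor $\Delta_T$.

Some component $T'$ of $\Delta_T$ has image of dimension $d-1$ in $Z$. Otherwise a general complete intersection curve in the image of $T$ would miss the image of $\Delta_T$. A curve of $T$ dominating it would have constant Newton polygon and would not be contracted, contrary to the hypothesis.

Intersection with $\lambda^{d-1}$ is a degree on $T$. Apply Propositions \ref{prop:nef} and \ref{prop:hasse} to this degree and to the pullback $M_T$ of $M$. Together with the induction hypothesis, they give
\[
c(M_T)\,(\lambda^d\cdot T)\ge(\lambda^{d-1}\cdot\Delta_T)\ge(\lambda^{d-1}\cdot T')>0 .
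\]
This proves the claim.

Taking $T=Y'$ shows that $\lambda$ is big. Its pushforward to $Y$ is big, and is $\Q$-linearly equivalent to a divisor supported on $\Delta$. Hence $\Delta$ is big.
\end{proof}

\subsection{Local systems}

\subsubsection{}\label{sss:companions}
We recall what is needed about lisse $\bar\Q_\ell$-sheaves on normal varieties over a finite field.

An irreducible sheaf has a constant twist whose determinant has finite order \cite[1.3.4]{Del1}. For this twist, the characteristic polynomials of Frobenius have coefficients in one number field \cite{Del2}. Their roots have absolute value $1$ at every place not above $p$ \cite{Laf}.

On a smooth variety, let $\LL$ be a sheaf whose characteristic polynomials have coefficients in a number field $E$. For each embedding $E\to\bar\Q_p$ there is an overconvergent $F$-isocrystal with the same characteristic polynomials, called a \emph{companion}. This is due to Abe \cite{Abe} for curves and to Kedlaya \cite{Ked2} in general. Companions of irreducible sheaves are irreducible.

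Let $\cE(\LL)$ be the sum of the companions over all embeddings, regarded as an $F$-isocrystal with coefficients in $\Q_p$. By semicontinuity, the Newton polygon of a sum is constant only if that of each summand is. The next lemma is essentially due to Koshikawa \cite{Kos} and Tsuzuki \cite{Tsu}.

\begin{lemma}\label{lem:finite}
On a smooth projective curve, if $\cE(\LL)$ has constant Newton polygon, then the semisimplification of $\LL$ has finite geometric monodromy.
\end{lemma}

\begin{proof}
After enlarging $E$ and twisting, we may assume that $\LL$ is irreducible with determinant of finite order. Each companion has a slope filtration by convergent subobjects \cite[Corollary 4.2]{Ked1}. These are overconvergent because the curve is proper. So each companion is isoclinic, necessarily of slope $0$.

The Frobenius eigenvalues thus have absolute value $1$ at all places. They are roots of unity of bounded degree, so the monodromy group has only finitely many traces. An irreducible linear group with this property is finite.
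\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We may assume that the irreducible summands of $\LL$ have determinants of finite order. Then $\LL$ is pure. Its pullback to any normal variety is geometrically semisimple \cite[3.4.1]{Del1}, so semisimplification does not change the geometric monodromy of such a pullback.

Let $X$ be a normal projective variety of positive dimension, with a morphism $f:X\to Y$ that is generically finite onto its image. It suffices to show that $K_X$ is big. All data descend to a finite field. Rational curves have trivial monodromy and are contracted by $f$, so $X$ is not uniruled.

Let $X'\to X$ be a smooth projective alteration. Let $\Delta$ and $\Delta'$ be the jump divisors of $\cE(\LL|_{X^\sm})$ and $\cE(\LL|_{X'})$. By Lemma \ref{lem:finite}, every curve of $X'$ with constant Newton polygon is contracted in $Y$. So $\Delta'$ is big, by Theorem \ref{B}(ii).

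Newton polygons at closed points are determined by the Frobenius eigenvalues of $\LL$. Hence the pushforward of $\Delta'$ is supported on $\Delta$, and $\Delta$ is big. Theorem \ref{A} now shows that $K_X$ is big.
\end{proof}

\section{Subvarieties of spinor Shimura varieties}\label{s:spin}

We now take $p>2$ and $k=\bar\F_p$, and use the notation of Theorem \ref{D}.

\subsection{The de Rham realization}

\subsubsection{}
On $S$ there is a vector bundle $\cV$ of rank $m+2$, with a perfect symmetric pairing and a compatible connection. It is the reduction of a self-dual $F$-crystal with Hodge slopes $(-1,0,\ldots,0,1)$; see \cite{MP1}.

The Hodge and conjugate filtrations are given by isotropic line subbundles $L$ and $C$, where $L$ has class $\lambda$. The line $C\cong L^{-p}$ is horizontal, and Frobenius induces a horizontal isomorphism
\[
\varphi:F^*(L^\perp/L)\iso C^\perp/C .
\]
The Kodaira--Spencer map $l\otimes x\mapsto(\nabla l,x)$ identifies $L\otimes(L^\perp/L)$ with $\Omega^1_S$.

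The data $(\cV,L,C,\varphi)$ extend to a toroidal compactification, and the connection has logarithmic poles there \cite{MP2,GK,And}. The class $\lambda$ comes from an ample class on the minimal compactification. We may therefore pull everything back to $Y$, away from codimension two, and $\lambda$ is big on $Y$. Since $Y$ is birational to a subvariety of $S$, the map
\begin{equation}\label{eq:ks}
L\otimes(L^\perp/L)\to\Omega^1_Y(\log D)
\end{equation}
is generically surjective.

\subsubsection{}\label{sss:basis}
At a geometric point of height $h$, the Hodge--Newton decomposition \cite[\S1.6]{Kat} splits the crystal into three summands. One is the Dieudonn\'e module of a one-dimensional formal group of height $h$, one is its dual, and one is unit-root. So the fiber of $\cV$ has a basis
\[
e_1,\ldots,e_h,\quad f_1,\ldots,f_h,\quad u_1,\ldots,u_{m+2-2h}
\]
with the following properties. The $e_i$ and the $f_i$ span isotropic subspaces orthogonal to the $u_j$, and $(e_i,f_j)=\delta_{i+j,h+1}$. We have $C=\langle e_1\rangle$ and $L=\langle f_1\rangle$. Finally, for $i<h$ and all $j$,
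\[
\varphi(e_i)=e_{i+1},\qquad\varphi(f_{i+1})=f_i,\qquad\varphi(u_j)=u_j .
\]

The subspaces $E_i=\langle e_1,\ldots,e_i\rangle$ are obtained recursively from $C$ by applying $\varphi$. At the generic point of $Y$ they are therefore defined over $k(Y)$ and horizontal. As $E_{h-1}\subset L^\perp$, the map (\ref{eq:ks}) kills $L\otimes E_{h-1}$.

\subsection{The explicit inequality}

\begin{proof}[Proof of Theorem \ref{D}]
Let $\pi:Y'\to Y$ be a finite normal cover over whose function field the basis of \S\ref{sss:basis} is defined. It suffices to prove the inequality on $Y'$. Let $G_i$ and $R$ be the subbundles of $\cV$ with generic fibers $\langle f_1,\ldots,f_i\rangle$ and $\langle e_1,\ldots,e_h,f_1,\ldots,f_h\rangle$.

Let $\gamma_i$ be the class of $G_i/G_{i-1}$, so that $\gamma_1=\lambda$. For $i<h$, the map $\varphi$ identifies $F^*(G_{i+1}/L)$ with the saturation of the image of $G_i$ in $C^\perp/C$. This gives a nonzero map $G_i/G_{i-1}\to F^*(G_{i+1}/G_i)$. Hence
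\[
\gamma_i\succeq p^{1-i}\lambda\succeq0 .
\]
The pairing gives a nonzero map $G_h/G_{h-1}\to\cV/C^\perp=L^p$. Its divisor of zeros $B$ satisfies
\[
(p-p^{1-h})\lambda\succeq B .
\]

Next consider the bundles
\[
Q=L^\perp/(L^\perp\cap R),\qquad Q'=C^\perp/(C^\perp\cap R).
\]
Both are subsheaves of full rank in $\cV/R$, and $\varphi$ induces $F^*Q\iso Q'$. The cokernel of $Q'\subset\cV/R$ is $\cV/(C^\perp+R)$. It is locally cyclic and is killed by the ideal of $B$. Hence
\[
\wedge^a(\cV/R)\subset(\wedge^aQ')(B)\quad\text{for every }a .
\]

Let $u$ be the exterior product of $a$ distinct vectors $u_j$, and let $v$ be its order in $\wedge^aQ$ along a prime divisor. As $\varphi(u)=u$, its order in $\wedge^aQ'$ is $pv$. The inclusions above give $pv\ge v-\ord(B)$. So the poles of $u$ in $\wedge^aQ$ are bounded by $B/(p-1)$.

Put $P=\pi^*\Omega^1_Y(\log D)$, and let $P_i$ be the saturation of the image of $L\otimes G_i$ under (\ref{eq:ks}). Each nonzero quotient $P_i/P_{i-1}$ is a line bundle of class $\succeq\lambda+\gamma_i\succeq\lambda$.

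Let $a$ be the rank of $P/P_h$. By \S\ref{sss:basis}, there is a generically surjective map $L\otimes Q\to P/P_h$. So some $u$ as above has nonzero image in $\det(P/P_h)\otimes L^{-a}$, and $c_1(P/P_h)\succeq a\lambda-B/(p-1)$. Adding these contributions gives
\[
c_1(P)\succeq d\lambda-\frac{B}{p-1}\succeq\Big(d-\frac{p-p^{1-h}}{p-1}\Big)\lambda .\qedhere
\]
\end{proof}

\subsection{The exceptional locus}

\begin{proof}[Proof of Theorem \ref{E}]
Suppose that $X\not\subset S_{ss}$ has dimension $d\ge1$. If $d\ge2$, the coefficient of $\lambda$ in Theorem \ref{D} is positive, so $K_Y+D$ is big.

Let $d=1$, and suppose that $\deg(K_Y+D)\le0$. The Kuga--Satake abelian scheme has nontrivial unipotent $\ell$-adic inertia at each point of $D$. If $D\ne0$, then $Y\smallsetminus D$ is $\mathbb A^1$ or $\mathbb G_m$, and its tame fundamental group is generated by one inertia group. This contradicts the semisimplicity of geometric monodromy.

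So $D=0$, and the height is constant by Remark \ref{rem:curves}. The $E_i$ are then subbundles with $E_h/E_{h-1}\cong L^{-p^h}$, and this line pairs perfectly with $L$. Hence $L^{p^h-1}$ is trivial, contradicting $\deg\lambda>0$. This proves the first assertion.

For the second, it is enough to show that $S_{ss}$ is projective and that its components are uniruled. By \cite[Theorem E]{HP}, each component is isomorphic to a connected component of the smooth projective variety
\[
S(\Omega_0)=\{\text{Lagrangians }\sL\subset\Omega_0\otimes k:\ \dim(\sL+\sigma\sL)=s+1\}.
\]
Here $\Omega_0$ is the nonsplit quadratic space over $\F_p$ of some dimension $2s$, and $\sigma$ is the Frobenius of $k$. The two components of $S(\Omega_0)$ are isomorphic, of dimension $s-1$, and $s\ge2$ when $m\ge3$. We recall the rational curves on it, which are familiar from the theory of supersingular K3 surfaces \cite{BL}.

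Write $\Omega_0=\langle v,v'\rangle\oplus\Omega_0'$ with $v,v'$ a hyperbolic pair. Put $\Omega'=\Omega_0'\otimes k$, and let $q$ be the quadratic form. For $\sL'\in S(\Omega_0')$ and $z\in\Omega'/\sL'$, let $\sL'_z$ be the Lagrangian spanned by
\[
v'+z-q(z)v\qquad\text{and}\qquad x-(x,z)v\quad(x\in\sL').
\]
It is the image of $\sL'\oplus\langle v'\rangle$ under the Eichler transformation attached to $z$, and it determines the pair $(\sL',z)$.

Suppose that $\sigma z-z\in\sL'+\sigma\sL'$. Then one Eichler transformation carries the pair $(\sL'_z,\sigma\sL'_z)$ to $(\sL'_0,\sigma\sL'_0)$, and so $\sL'_z\in S(\Omega_0)$. The $z$ with this property form the kernel of a homomorphism $\mathbb G_a^{s-1}\to\mathbb G_a^{s-2}$, which contains a copy of $\mathbb G_a$. As $\sL'$ varies in $S(\Omega_0')$, the resulting rational curves sweep out a subset of dimension $s-1$. Hence the components of $S(\Omega_0)$ are uniruled.
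\end{proof}

\end{document}
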